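\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divergence}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\heat}{\left(\tfrac d{dt}-\Delta\right)}
\newcommand{\umin}{\underline{u}}
\newcommand{\umax}{\overline{u}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Uniqueness for mean curvature flow without singularities]
{Uniqueness and non-uniqueness for mean curvature flow without singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that mean curvature flow of a complete graph is unique if its
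initial gradient grows at most quadratically in the ambient position.
The exponent two is optimal, even for smooth entire graphs. Without a
growth condition, uniqueness fails over every open set. We also
identify the level set flows of the graph and of its domain, with no
assumption on fattening.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Results}
Let $n\ge1$ and let $A\subset\R^{n+1}$ be open and non-empty. A locally
Lipschitz function $u_0\colon A\to\R$ is called maximal if its sublevel
sets are compact. For such a function, S\'aez and Schn\"urer \cite{SS}
construct a complete solution to
\begin{equation}\label{mcf}\tag{MCF}
 \dot u=\sqrt{1+|Du|^2}\,\divergence\left(\frac{Du}{\sqrt{1+|Du|^2}}\right),
 \qquad u(\cdot,0)=u_0,
\end{equation}
defined on moving domains $\Omega_t$. If the level set flow of
$\partial A$ does not fatten, they show that $\Omega_t$ agrees with the
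level set evolution of $A$ up to a null set. They ask whether the
solution is unique, whether the level set flow of $\graph u_0$ can
fatten, and whether this is related to fattening of $\partial A$. For
$A=\R^{n+1}$, the first question is the uniqueness problem for the
entire solutions of Ecker and Huisken \cite{EH2}; see \cite{DS}.

We answer these three questions. Solutions are understood as in
Definition~\ref{def sol}, which imposes no growth condition on them. We
write $F_t$ for the level set flow of closed sets and $I_t$ for that of
open sets, see Appendix~\ref{app}.

\begin{theorem}[Uniqueness]\label{uniq thm}
Let $u_0$ be maximal, or let $A=\R^{n+1}$ and $u_0$ be locally
Lipschitz. Suppose that
\begin{equation}\label{growth}
 |Du_0|\le c\left(1+|x|^2+u_0^2\right)\quad\text{almost everywhere in }A.
\end{equation}
Then \eqref{mcf} has exactly one solution. If $u_0$ is maximal, this
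solution satisfies $\graph u(\cdot,t)=F_t(\graph u_0)$ and
$\Omega_t=I_t(A)$ for all $t\ge0$.
\end{theorem}

Every open set carries a maximal function satisfying \eqref{growth}.
Indeed, the function $u_0=\dist(x,\partial A)^{-1}+|x|^2$, proposed in
\cite{SS} to define a weak evolution of $\partial A$, has
$|Du_0|\le u_0^2+2|x|$. That weak evolution is therefore well defined,
and it equals $\partial I_t(A)$ whether or not $\partial A$ fattens.

The exponent in \eqref{growth} cannot be increased.

\begin{theorem}[Optimality]\label{sharp thm}
For every $\delta>0$ there is $u_0\in C^\infty(\R^{n+1})$ with
\[|x|\le u_0\le c(1+|x|)\quad\text{and}\quad|Du_0|\le c(1+|x|)^{2+\delta}\]
for which \eqref{mcf} has uncountably many entire solutions.
\end{theorem}

In particular, the solutions of Ecker and Huisken are not unique over
$\R^2$. Over the real line they are unique, see \cite{DS}. No condition
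on the domain alone restores uniqueness.

\begin{theorem}[Non-uniqueness over every domain]\label{domain thm}
Let $f\colon A\to\R$ be smooth and maximal and let $E\subset A$ be
compact. Then there is a smooth maximal function $u_0\ge f$ on $A$ with
$u_0=f$ on $E$ for which \eqref{mcf} has uncountably many solutions. If
$A$ is a ball, all of them are defined on the same shrinking balls.
\end{theorem}

Our last theorem removes the non-fattening hypothesis from the weak
flow theorem of \cite{SS}. It holds for every maximal initial value.

\begin{theorem}[Weak flow]\label{weak thm}
Let $u_0$ be maximal. Then there are a smallest solution $\umin$ and a
largest solution $\umax$, and the following hold for all $t\ge0$.
\begin{enumerate}[(i)]
\item $F_t(\graph u_0)=\{(x,z)\colon\umin(x,t)\le z\le\umax(x,t)\}$, and
this set is the union of the graphs at time $t$ of all solutions.
\item The domain of $\umax(\cdot,t)$ is exactly $I_t(A)$. The domain of
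any solution satisfies $I_t(A)\subset\Omega_t\subset F_t(\overline A)$.
\end{enumerate}
\end{theorem}

Thus $\graph u_0$ fattens precisely when uniqueness fails. By
Theorems~\ref{uniq thm} and~\ref{domain thm}, both alternatives occur
over every $A$, regardless of the behaviour of $\partial A$.

\subsection*{Strategy of proof}
For uniqueness, we embed $\graph u_0$ into the family of its parallel
hypersurfaces and estimate how fast the corresponding flows separate.
The linearized equation has a drift term that need not be bounded. We
absorb it with the function $\log v-v$, where $v=\sqrt{1+|Du|^2}$.

Both counterexamples use that a hole in a wall of thickness $\eps$
spreads with speed comparable to $1/\eps$, and so does a plug in a
trench of width $\eps$. In Theorem~\ref{sharp thm}, a wall and a trench
run side by side to infinity. In the smallest solution, a hole arrives
from infinity and destroys the wall. In the largest one, a plug arrives
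from infinity, fills the trench and preserves the wall.

Theorem~\ref{domain thm} uses closely spaced walls with a common
opening. On their own they vanish almost at once. If the opening is
blocked, they merge into a solid block instead. That block can close
the opening of another family of walls. We build an infinite chain of
such families.

\subsection*{Literature}
For entire graphs, G.~Barles, S.~Biton and O.~Ley \cite{BBL} related
uniqueness to fattening. Theorem~\ref{weak thm} develops their point of
view and the arguments of \cite[Section 9]{SS}. Together with
M.~Bourgoing \cite{BBBL}, they proved uniqueness under
$|Du_0|\le c(1+|x|)^\nu$ with $\nu<(1+\sqrt5)/2$. Uniqueness is also
known for entire initial values that are radial \cite{BChL} or convex
at infinity \cite{BCL}. P.~Daskalopoulos and M.~S\'aez \cite{DS} proved
it within the class of proper solutions that obey a lower bound on the
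second fundamental form.

W.~Maurer \cite{Mau} showed that the domains of any solution satisfy an
avoidance principle. He also observed non-uniqueness for two adjacent
grim reapers over a punctured interval. There the two solutions have
different domains. Fronts that arrive from infinity go back to
T.~Ilmanen \cite[Example 7.3]{Ilm1}; see \cite{BBF} for recent examples.
Lemma~\ref{extinct lem} localizes the instantaneous extinction theorem
of L.\,C.~Evans and J.~Spruck \cite[Theorem 8.1]{ES}. Our barriers use
the idea of expanding holes, as in B.~White \cite{Wh}, and rotated
Angenent ovals, as in \cite{BLT}.

\subsection*{Organization of the paper}
Section~\ref{def sec} contains the definitions and a barrier lemma. We
derive an a priori estimate in Section~\ref{est sec} and deduce
uniqueness in Section~\ref{uniq sec}. Theorem~\ref{weak thm} is proved
in Section~\ref{weak sec}. The counterexamples are in
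Sections~\ref{sharp sec} and~\ref{domain sec}. The appendix lists the
known facts (L1)--(L4) on level set flow that we use.

\subsection*{Open problems}
We do not settle the following questions.
\begin{enumerate}
\item Which logarithmic factors can be admitted in \eqref{growth}?
\item What is the optimal exponent if $A$ is a ball?
\item Can uniqueness fail for a bounded entire initial value?
\end{enumerate}

\section{Solutions and barriers}\label{def sec}

We write $X=(x,z)\in\R^{n+1}\times\R$ and extend functions by $+\infty$
outside their domains. The initial values in our theorems then become
continuous maps into $(-\infty,\infty]$. The closed subgraph and
epigraph of $f$ are denoted by $\{z\le f\}$ and $\{z\ge f\}$.

\begin{definition}\label{def sol}
A solution with initial value $u_0$ is a continuous map
$u\colon\R^{n+1}\times[0,\infty)\to(-\infty,\infty]$ with
$u(\cdot,0)=u_0$ that is smooth and solves \eqref{mcf} on
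$\{u<\infty,\ t>0\}$. Its domain at time $t$ is
$\Omega_t=\{u(\cdot,t)<\infty\}$.
\end{definition}

For any solution, $\{z\le u\}$ and $\{z\ge u\}$ are weak set flows in
the sense of Appendix~\ref{app}. Indeed, a first contact with a smooth
compact flow would occur on the graph at a positive time, contrary to
the strong maximum principle. If $u_0$ is maximal, comparison with
spheres shows that $u$ is bounded below and proper on bounded time
intervals. Hence in this case our solutions are exactly the singularity
resolving solutions of \cite[Definition 2.1]{SS}.

Let $S\subset\R^m\times[0,\infty)$ be closed. We call a point
$(X,t)\in S$ with $t>0$ \emph{protected} if there is a $C^2$ function
$\phi$ near $(X,t)$ with two properties. First, near $(X,t)$ and at
times $\le t$, the set $\{\phi\ge0\}$ lies in $S$. Second, either
$\phi(X,t)>0$, or at $(X,t)$ we have $\phi=0$ and
\begin{equation}\label{barrier}
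 \dot\phi<\tr_TD^2\phi\quad\text{for every hyperplane }T\perp D\phi.
\end{equation}

\begin{lemma}\label{barrier lem}
Let $Z$ be a weak set flow, possibly empty. If all points of
$S\setminus Z$ with $t>0$ are protected, then $S\cup Z$ is a weak set
flow.
\end{lemma}
\begin{proof}
Suppose that a smooth compact flow $(N_s)$ first meets $S\cup Z$ at
$(X,t)$. This point is not in $Z$, so it is protected. We have $\phi<0$
on $N_s$ near $X$ for $s<t$ close to $t$. Hence $\phi(X,t)=0$, the
hyperplane $T=T_XN_t$ is orthogonal to $D\phi$, and
$0\le\heat\phi=\dot\phi-\tr_TD^2\phi$. This contradicts \eqref{barrier}.
\end{proof}

\section{A priori estimates}\label{est sec}

Let $(M_t)_{t\ge0}$ be a smooth flow of entire graphs with bounded
gradient, parametrized so that it moves in the normal direction. As
usual, $|A|$ is the norm of the second fundamental form. Set
$\rho=1+|X|^2+2(n+1)t$. By \cite{EH1},
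\begin{equation}\label{evol}
 \heat\rho=0,\qquad\heat v^{-1}=|A|^2v^{-1}.
\end{equation}
Also $|\nabla\rho|^2\le4\rho$. If $J$ solves the linearization of
\eqref{mcf}, then $J/v$ is the corresponding normal variation, and it
solves the same equation as $v^{-1}$. Therefore
\[\LL J=0,\quad\text{where}\quad
 \LL=\tfrac d{dt}-\Delta+2\langle\nabla\log v,\nabla\,\cdot\,\rangle.\]

\begin{theorem}\label{est thm}
Let $J$ be bounded with $\LL J=0$. If $v\le c_0\rho$ and $J\le c_0\rho$
at $t=0$, then $v\le c_0\rho$ and $J\le2c_0e^{16c_0t}\rho$ for all
$t\ge0$.
\end{theorem}
\begin{proof}
By \eqref{evol}, $\heat\left(v^{-1}-(c_0\rho)^{-1}\right)\ge0$. The
function in brackets is positive outside a compact set, since $v$ is
bounded. The maximum principle gives $v\le c_0\rho$.

Next, \eqref{evol} implies $\LL v=-v|A|^2$ and
$\LL\log v=-|A|^2+|\nabla\log v|^2$. Set
\[\Phi=2c_0\rho+\log v-v.\]
As $1\le v\le c_0\rho$, we have $c_0\rho\le\Phi\le2c_0\rho$. Moreover,
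\begin{align*}
 \LL\Phi&=4c_0\langle\nabla\log v,\nabla\rho\rangle+|\nabla\log v|^2+(v-1)|A|^2\\
 &\ge-4c_0^2|\nabla\rho|^2\ge-16c_0^2\rho\ge-16c_0\Phi.
\end{align*}
Thus $e^{16c_0t}\Phi-J$ is a supersolution for $\LL$. It is
non-negative at $t=0$ and positive outside a compact set, so it is
non-negative everywhere.
\end{proof}

\section{Uniqueness}\label{uniq sec}

\begin{proof}[Proof of Theorem~\ref{uniq thm}]
Existence is proved in \cite{SS,EH2}. The assertions about level set
flows follow from uniqueness and Theorem~\ref{weak thm}, whose proof is
independent of this section. It remains to show uniqueness.

Let $d$ be the signed distance to the closed set $\graph u_0$, positive
below it. Suppose that $d$ is differentiable at $X\notin\graph u_0$,
and let $Y$ be the nearest point of the graph. The ball about $X$
through $Y$ lies on one side of the graph. By \eqref{growth}, the graph
has Lipschitz constant at most $c(1+|Y|^2)+1$ near $Y$. Hence
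$-\partial_zd(X)\ge c'(1+|Y|^2)^{-1}$ with $c'>0$. Since
$|Y|\le2|X|+|d(0)|$, we obtain, with a new constant $c'>0$,
\[-\partial_zd\ge\frac{c'}{1+|X|^2}\quad\text{almost everywhere in }\R^{n+2}.\]

For $0<\eps\le1$ set $w_0^\eps=d*\eta_\eps-\eps z$, where $\eta_\eps$ is
a standard mollifier. All derivatives of $w^\eps_0$ of positive order
are bounded, and there is $c_0$ independent of $\eps$ such that
\[|Dw_0^\eps|\le2,\qquad
 -\partial_zw_0^\eps\ge\max\left\{\eps,\frac2{c_0(1+|X|^2)}\right\}.\]
So the level sets $\{w_0^\eps=s\}$, $s\in\R$, are graphs of entire
functions $U(\cdot,0;s)$ whose derivatives in $(x,s)$ of positive order
are bounded. Let $U(x,t;s)$ be their evolutions with bounded gradient
\cite{EH1}. Along them \eqref{mcf} is uniformly parabolic. By standard
theory, $U$ is smooth in $(x,t,s)$, its first derivatives are bounded
on bounded time intervals, and $J=-\partial_sU$ solves the linearized
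equation with $1/2\le J\le1/\eps$. At $t=0$ we have
\[J=(-\partial_zw_0^\eps)^{-1}\le c_0\rho/2,\qquad
 v=|Dw^\eps_0|\,J\le c_0\rho.\]
Define $w^\eps$ by $w^\eps(x,U(x,t;s),t)=s$. This is a smooth solution
of the level set equation \eqref{weq}, and Theorem~\ref{est thm} gives
\begin{equation}\label{mono}
 -\partial_zw^\eps=\frac1J\ge\frac{e^{-16c_0t}}{2c_0\rho}.
\end{equation}

By (L4), $\tanh w^\eps$ converges locally uniformly to the solution $w$
of \eqref{weq} with initial value $\tanh d$. By \eqref{mono}, $w$ is
non-increasing in $z$, and strictly decreasing near each of its zeros.
So $w(x,\cdot,t)$ has at most one zero. For every solution $u$, (L1)
gives
\[\{z\le u\}\subset\{w\ge0\},\qquad\{z\ge u\}\subset\{w\le0\}.\]
If two solutions satisfied $u_1(x,t)<u_2(x,t)\le\infty$, then
$w(x,\cdot,t)$ would vanish between these values. This is impossible.
\end{proof}

\section{The level set flow and extremal solutions}\label{weak sec}

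Throughout this section $u_0$ is maximal. If $f$ is Lipschitz and
constant outside a compact set, let $u[f]$ be the bounded Lipschitz
solution starting from $f$. It depends monotonically, and continuously
in the supremum norm, on $f$. If $f$ is maximal, let
$u[f]=\lim_{L\to\infty}u[\min\{f,L\}]$ be the solution of
\cite[Theorem 8.2]{SS}.

The estimates in \cite[Sections 5 and 6]{SS} depend on the initial
value only through its lower bound and its gradient on sublevel sets.
Combined with \cite[Lemma 7.3]{SS}, as in the proof of the existence
theorem there, they give the following statement.

\begin{lemma}[Compactness, \cite{SS}]\label{cpt lem}
Let $f_j\ge\min\{u_0,j\}-1$ be functions of either kind with
$f_j\to u_0$ pointwise. Suppose that for each $a$ the gradients $Df_j$
are uniformly bounded on $\{u_0<a\}$ for large $j$. Then a subsequence
of $u[f_j]$ converges pointwise to a solution with initial value $u_0$.
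\end{lemma}

\begin{proposition}\label{ext prop}
There are solutions $\umin$ and $\umax$ with
\[F(\{z\le u_0\})=\{z\le\umax\},\qquad F(\{z\ge u_0\})=\{z\ge\umin\}.\]
Every solution satisfies $\umin\le u\le\umax$.
\end{proposition}
\begin{proof}
For large $j$ set
\[f_j^-=\min\{u_0,j\}-\frac1j,\qquad
 f_j^+=u_0+\frac1{j-u_0}\quad\text{on }\{u_0<j\}.\]
By Lemma~\ref{cpt lem}, subsequences of $u[f_j^-]$ and $u[f_j^+]$
converge to solutions $\umin$ and $\umax$.

The sublevel sets of $u_0$ are compact in $A$. Hence $\{z\ge f_j^+\}$
has positive distance from $\{z\le u_0\}$, and $\{z\le f_j^-\}$ has
positive distance from $\{z\ge u_0\}$. By (L1) and (L3),
\begin{equation}\label{strict}
 F(\{z\le u_0\})\subset\{z<u[f_j^+]\},\qquad
 F(\{z\ge u_0\})\subset\{z>u[f_j^-]\}.
\end{equation}
Letting $j\to\infty$ gives one inclusion in each identity. By (L1),
every solution has $\{z\le u\}\subset F(\{z\le u_0\})$ and
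$\{z\ge u\}\subset F(\{z\ge u_0\})$. This gives the remaining claims.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{weak thm}]
(i) Let $w$ solve \eqref{weq} with the truncated signed distance to
$\graph u_0$ as initial value. Then $F(\graph u_0)=\{w=0\}$ is the
intersection of the two flows in Proposition~\ref{ext prop}.

Suppose that $\umin(x,t)<z<\umax(x,t)$. By \eqref{strict} there are
$L_j\ge j$ with
\[u[f_j^-](x,t)<z<u[\min\{f_j^+,L_j\}](x,t).\]
So some convex combination $f_j$ of these two initial values satisfies
$u[f_j](x,t)=z$. Lemma~\ref{cpt lem} yields a solution with $u(x,t)=z$.

(ii) By Proposition~\ref{ext prop} and translation invariance,
$\{z>\umax(\cdot,t)-h\}=I_t(\{z>u_0-h\})$. As $h\to\infty$, the left
side increases to $\{\umax(\cdot,t)<\infty\}\times\R$. By (L2), the
right side increases to $I_t(A\times\R)=I_t(A)\times\R$. Finally, any
solution has $u\le\umax$ and $\{z\ge u\}\subset F(\overline A\times\R)$.
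\end{proof}

In particular, there are uncountably many solutions as soon as
$\umin\ne\umax$.

\section{Optimality of the growth condition}\label{sharp sec}

We may assume $\delta\le1$. Write
$x=(r,y,\xi)\in\R\times\R\times\R^{n-1}$ and set
\[\sigma(r)=r^{-1-\delta},\qquad c_n=\frac1{128(n+3)},\qquad
 \theta=\frac{c_n\delta}{400}.\]
Choose a smooth function $\beta\colon\R\to[0,1]$ with
\[\beta=1\text{ on }(-\infty,-1]\cup[0,\theta],\qquad
 \beta=0\text{ on }[-\tfrac12,-2\theta]\cup[2\theta,\infty).\]
Choose a smooth $\gamma\ge0$ with $\gamma(r)=0$ for $r\le1$ and
$\gamma(r)=r$ for $r\ge2$. For a constant $\Lambda>0$ define
\[u_0=\sqrt{1+|x|^2}+\Lambda\,\gamma(r)\,\beta\big(y/\sigma(r)\big),\]
where the second term is zero for $r\le1$. This function is smooth and
maximal, and it obeys the bounds in Theorem~\ref{sharp thm}.

The plug and the hole will be located at
\[p=p(t)=\left(\frac{400}{\delta t}\right)^{1/\delta}\quad\text{and}\quad
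 q=q(t)=\left(\frac{c_n}t\right)^{1/\delta}=\theta^{1/\delta}p.\]
Both tend to infinity as $t\searrow0$, and
\begin{equation}\label{speeds}
 \dot p=-\frac1{400\,\sigma(p)},\qquad\dot q=-\frac1{400\,\theta\sigma(q)}.
\end{equation}
Let $x_t=\left(q,\frac12\theta\sigma(q),0\right)$.

\begin{proposition}\label{low prop}
For every $\Lambda$, we have $\umin(x_t,t)\le3q(t)$ for all small $t>0$.
\end{proposition}

\begin{proposition}\label{up prop}
If $\Lambda$ is large, then $\umax(x_t,t)\ge4q(t)$ for all small $t>0$.
\end{proposition}

These propositions and Theorem~\ref{weak thm} imply
Theorem~\ref{sharp thm}. All solutions are entire because
$I_t(\R^{n+1})=\R^{n+1}$.

\begin{proof}[Proof of Proposition~\ref{low prop}]
Let $Z=F(\{z\ge u_0\})=\{z\ge\umin\}$. Write $Y=(r,\xi,z)$ and
$Y_s=(s,0,3s)$.

\emph{Step 1: The space on both sides of the wall stays open.} We claim
that for large $s$,
\begin{equation}\label{plates}
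 \left\{|Y-Y_s|\le2,\ |y|=5\theta\sigma(s),\ 0\le t\le c_ns^{-\delta}\right\}\subset Z.
\end{equation}
If $|Y-Y_s|\le s/4$, then $1/2\le\sigma(r)/\sigma(s)\le2$. If also
$4\theta\sigma(s)\le|y|\le\sigma(s)/4$, then $\beta(y/\sigma(r))=0$, and
$u_0\le2+3s/2<z$. Write either of these two intervals for $y$ as
$|y-y_0|\le\pi/(2\lambda)$. Then $4\pi\le\lambda\sigma(s)\le16$. On this
slab consider
\[\phi=\cos\big(\lambda(y-y_0)\big)-P,\qquad
 P=e^{(n+3)\lambda^2t}\,\frac{\cosh(\lambda|Y-Y_s|)}{\cosh(\lambda s/4)}.\]
The function $P$ is convex in $Y$ and $\Delta P\le(n+1)\lambda^2P$.
Where $\phi=0$, every hyperplane $T$ therefore satisfies
$\tr_TD^2\phi\ge-(n+2)\lambda^2P>\dot\phi$. By Lemma~\ref{barrier lem},
$\{\phi\ge0\}$ is a weak set flow. It starts in $\{z\ge u_0\}$, so it
lies in $Z$.

At the points of \eqref{plates} in this slab, the cosine is at least
$\sin(4\pi\theta)$. There $(n+3)\lambda^2t\le\lambda s/8$, so
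$P\le2e^{\lambda(2-s/8)}$. This proves \eqref{plates} for large $s$.

\emph{Step 2: A hole arrives from infinity.} Set
$\eps=\theta\sigma(q(t))$, which increases with $t$, and now let
\[\phi=1-|Y-Y_q|^2+\frac{y^2}\eps,\qquad
 S=\{\phi\ge0,\ |y|\le5\eps,\ 0<t\le t_0\}\]
for a small $t_0$. The set $S$ is closed, since it leaves every compact
set as $t\searrow0$. On $S$ we have $|Y-Y_q|\le2$. As
$t=c_nq^{-\delta}$, \eqref{plates} shows that the points of $S$ with
$|y|=5\eps$ lie in $Z$.

At a point of $S$ with $\phi=0$ we have $|Y-Y_q|\ge1$ and
$|y|/\eps\le5$. Hence the projection of $e_y$ onto $T=D\phi^\perp$ has
squared length at least $1/26$. By \eqref{speeds}, for small $t_0$,
\[\dot\phi\le4\sqrt{10}\,|\dot q|\le\frac{13}{400\,\eps}
 <\frac1{13\,\eps}-2(n+1)\le\tr_TD^2\phi.\]
Lemma~\ref{barrier lem} and (L1) give $S\subset Z$. Finally,
$(x_t,3q,t)\in S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{up prop}]
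Fix a smooth non-decreasing function $\chi$ with $\chi(s)=s$ for
$s\le1/2$ and $\chi(s)=1$ for $s\ge2$. Constants $C$ depend only on $n$,
$\delta$ and $\chi$. We use two large constants $\mu$ and $R$, which
also depend only on these data.

\emph{Step 1: The barrier.} Set
\[\zeta(z)=\left(R^3+(\max\{z,0\}/\Lambda)^3\right)^{1/3}.\]
For $\Lambda\ge1$ this is a $C^2$ function with
$|\zeta'|+|\zeta''|\le C$. If $z\le\mu p$, then
$\zeta\le R+\mu p/\Lambda$. Since $tp^\delta=400/\delta$, we can take
$\Lambda\ge32$ so large and $t_0\le1/4$ so small that $p(t_0)\ge R$ and
\begin{equation}\label{zeta}
 \mu t\zeta^\delta\le1\quad\text{for }z\le\mu p(t),\ 0<t\le t_0.
\end{equation}
For $r>R/2$ and $0<t\le t_0$ define
\begin{gather*}
 \ell=\tfrac\theta{20}\big(\sigma(r)+\sigma(p)\big),\qquad
 a=\theta\sigma(r)-y,\qquad b=\max\{b_1,b_2,b_3\},\\
 b_1=y-t\theta\sigma(r),\qquad b_2=-y-(1+t)\sigma(r),\qquad
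 b_3=r-p+\frac{y^2}{\sigma(r)},\\
 h_1=\frac{z-\mu p}{\sigma(p)},\qquad
 h_2=\zeta^{1+\delta}(\zeta-r)+\mu t\zeta^{2+2\delta},\qquad
 P=e^{h_1}+e^{h_2}.
\end{gather*}
Let $S$ be the closure of the set where
\[\ell\,\chi\big(\min\{a,b\}/\ell\big)\ge P.\]
Here $\{a\ge0\}$ describes the outer face of the wall and $\{b<0\}$ the
trench, which is plugged at $r=p$. The term $P$ cuts off the barrier
from above and from the left.

For $t>0$ we have $P\le\ell\le1$ on $S$. Hence $\min\{a,b\}>0$,
$z\le\mu p$ and $r\ge\zeta\ge R$ there. Since $p\to\infty$ as
$t\searrow0$, each point of $S$ at $t=0$ satisfies $r\ge R$,
$z\le\Lambda r$ and $y/\sigma(r)\in(-\infty,-1]\cup[0,\theta]$. So $S$
starts in $\{z\le u_0\}$. We show that every point of $S$ with $t>0$ is
protected. Fix such a point.

\emph{Step 2: The cross-section.} If $b\le2\ell$, then $r\le p+1$. Thus
$\sigma(p)\le2\sigma(r)$ and $\ell\le\frac3{20}\theta\sigma(r)$, and so
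$a=(1-t)\theta\sigma(r)-b_1\ge3\ell$. Therefore $a$ and $b$ are not both
$\le2\ell$.

If $\min\{a,b\}>2\ell$, set $\psi=\ell$. Otherwise set
$\psi=\ell\chi(f/\ell)$, where $f=a$ if $a\le2\ell$, and $f$ is one of
the $b_i$ attaining the maximum if $b\le2\ell$. In all cases
$\psi\le\ell\chi(\min\{a,b\}/\ell)$ near our point, with equality at it.
So $\phi=\psi-P$ is an admissible test function, and we may assume
$\phi=0$ at the point. We claim that there
\begin{equation}\label{cross}
 1\le|Df|\le C,\qquad|\dot f|+|D^2f|\le\frac C\ell,\qquad
 \dot f-\tr_{Df^\perp}D^2f\le-\theta r^{-4}.
\end{equation}
For $f=a,b_1,b_2$, the first two statements are clear. The last
expression is at most $-\theta\sigma''/2$, $-\theta(\sigma-\sigma'')$
and $-\sigma+2\sigma''$, respectively, where $\sigma=\sigma(r)$. This
proves \eqref{cross} in these cases, as $r\ge R$ and $\delta\le1$.

If $f=b_3$, then $b_1,b_2\le2\ell$ give $|y|\le2\sigma(r)$. Since
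$b_3>0$, we get $|r-p|\le1$ and so $\sigma(r)\le2\sigma(p)$. Moreover,
\[1\le\partial_rf\le C,\qquad|\partial_yf|\le4,\qquad
 \left|D^2f-\frac2{\sigma(r)}\,e_y\otimes e_y\right|\le C.\]
By \eqref{speeds},
\[\dot f-\tr_{Df^\perp}D^2f\le\frac1{200\,\sigma(r)}-\frac2{17\,\sigma(r)}+C\le-1.\]
As $\ell\le\sigma(r)$, this proves \eqref{cross}.

\emph{Step 3: The cut-off.} Let $T\perp D\phi$ be a hyperplane. We
claim that
\begin{equation}\label{psi}
 \dot\psi-\tr_TD^2\psi\le-\theta r^{-4}+C\left(\frac P{\ell^2}+\frac{|DP|}\ell\right).
\end{equation}
If $\min\{a,b\}<\ell/2$, then $\psi=f$ near the point. Since
$|Df|\ge1$, the orthogonal projections onto $T$ and onto $Df^\perp$
differ by at most $C|DP|$. So \eqref{psi} follows from \eqref{cross}.
Otherwise $P=\psi\ge\ell/2$. Then \eqref{cross} and
$|\dot\ell|+|D\ell|+|D^2\ell|\le C$ give
$|\dot\psi|+|D^2\psi|\le C/\ell\le CP/\ell^2$. Since also
$\theta r^{-4}\le2P/\ell^2$, \eqref{psi} holds again.

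It follows that
\begin{equation}\label{final}
 \dot\phi-\tr_TD^2\phi\le-\theta r^{-4}+\sum_{i=1}^2e^{h_i}\big(CQ_i-\dot h_i\big),
 \quad Q_i=\ell^{-2}+|Dh_i|^2+|D^2h_i|.
\end{equation}
We have $Q_1\le C\sigma(p)^{-2}$. As $z\le\mu p$ and $\sigma(p)$
increases in time, $\dot h_1\ge\frac\mu{400}\sigma(p)^{-2}$. So the
first summand is non-positive if $\mu$ is large.

By \eqref{zeta} and $r\ge\zeta$, we have $Q_2\le Cr^{2+2\delta}$, while
$\dot h_2=\mu\zeta^{2+2\delta}$. If $r\le4\zeta$, the second summand is
therefore non-positive for large $\mu$. If $r\ge4\zeta$, then
\eqref{zeta} gives
\begin{equation}\label{tail}
 h_2\le\zeta^{1+\delta}(2\zeta-r)\le-r/2.
\end{equation}
The second summand is then at most $Cr^4e^{-r/2}$, which is less than
$\theta r^{-4}$ if $R$ is large. In both cases \eqref{final} implies
\eqref{barrier}. By Lemma~\ref{barrier lem} and (L1),
$S\subset F(\{z\le u_0\})=\{z\le\umax\}$.

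\emph{Step 4: Conclusion.} Consider the point $(x_t,4q,t)$ for small
$t$. As $q\le p$, there
\[\min\{a,b\}\ge\tfrac14\theta\sigma(q)\ge2\ell,\qquad
 \ell\ge\tfrac1{20}\theta\sigma(q).\]
We have $h_1\le-q$ if $\mu\ge5$. Also $\zeta\le R+q/8\le q/4$, so
$h_2\le-q/2$ by \eqref{tail}. Hence $P\le2e^{-q/2}<\ell$, and the point
lies in $S$.
\end{proof}

\section{Non-uniqueness over arbitrary domains}\label{domain sec}

We first show that a wall of zero thickness with an opening has no
effect on the level set flow, whatever it is attached to.

\begin{lemma}\label{extinct lem}
Let $K\subset\R^m$ be closed and $O\subset\R^m$ open. Let
$\Sigma\subset O$ be a smooth embedded hypersurface, closed in $O$.
Suppose that $K\cap O\subset\Sigma$ and that no component of $\Sigma$
is contained in $K$. Then $F_t(K)=F_t(K\setminus O)$ for all $t>0$.
\end{lemma}
\begin{proof}
The closure of $F(K)\cap\{t>0\}$ is a weak set flow. Let
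$K^+\subset K$ be its slice at $t=0$. By (L1), it suffices to prove
$K^+\cap O=\emptyset$. If this fails, there is $X_0\in K^+\cap\Sigma$
which is a limit of points of $\Sigma\setminus K^+$.

Near $X_0$, let $d$ be the signed distance to $\Sigma$ and $\pi$ the
nearest point projection. Fix a small $\varrho>0$. Comparison with
balls of a fixed radius that touch $\Sigma$ from either side yields $L$
with
\begin{equation}\label{thin}
 F_t(K)\cap B_{4\varrho}(X_0)\subset\{|d|<Lt\}\quad\text{for small }t>0.
\end{equation}
Choose $X_1\in\Sigma\setminus K^+$ with $|X_1-X_0|<\varrho$. Choose
$0<\eta<\varrho$ such that $F_t(K)$ misses $B_{3\eta}(X_1)$ for small
$t>0$. The function $\psi=|\pi(X)-X_1|^2$ satisfies $D\psi\perp Dd$. As
$\varrho$ is small, there is $c>0$ with $|D\psi|\ge c$ on
$B_{3\varrho}(X_0)\cap\{\psi\ge\eta^2\}$. Set $\alpha=c^2/(c^2+4L^2)$.
For small $t_2>0$ let $t_1=t_2e^{-\varrho^2/\alpha}$ and
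\begin{gather*}
 \phi=\eta^2+\alpha\log\frac t{t_1}+\frac{d^2}t-\psi,\\
 S=\{X\in B_{4\varrho}(X_0),\ t_1\le t\le t_2,\ |d|\le Lt,\ \phi\ge0\}.
\end{gather*}
On $S$ we have $\psi\le3\varrho^2$, so $S$ is compact and lies over
$B_{3\varrho}(X_0)$. Its slice at $t_1$ lies in $B_{3\eta}(X_1)$.
Together with \eqref{thin}, this shows that the points of $S$ with
$t=t_1$ or $|d|=Lt$ form a compact subset of $I(\R^m\setminus K)$. By
(L2), they lie in $F(K')$ for some compact $K'$ disjoint from $K$.

At a point of $S$ with $\phi=0$ we have $\psi\ge\eta^2$ and
$D\phi=\frac{2d}tDd-D\psi$. So the projection of $Dd$ onto
$T=D\phi^\perp$ has squared length at least $\alpha$. For small $t_2$,
\[\tr_TD^2\phi\ge\frac{2\alpha}t-C>\frac\alpha t\ge\dot\phi.\]
By Lemma~\ref{barrier lem} and (L1), $S\subset F(K')$. By (L3), $S$ is
disjoint from $F(K)$.

At time $t_2$, the set $S$ contains all points near $X_0$ with
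$\psi\le\varrho^2$ and $|d|\le Lt_2$. In view of \eqref{thin}, a fixed
neighbourhood of $X_0$ misses $F_{t_2}(K)$ for every small $t_2>0$.
This contradicts $X_0\in K^+$.
\end{proof}

If the openings are blocked, the same walls produce a solid region.

\begin{lemma}\label{fill lem}
Let $W\subset\R^{n+1}$ be open and convex and let $W'\subset W$ be open
and non-empty. Every $x_1\in W$ has an open neighbourhood $V$ with the
following property. For each small $\tau>0$ there are finitely many
disjoint smooth compact connected hypersurfaces $\Sigma_i\subset W$,
all meeting $W'$, such that
\[V\subset I_\tau(N\cup W')\quad\text{for every open set }
 N\supset\Gamma:=\bigcup_i\Sigma_i\setminus W'.\]
\end{lemma}
\begin{proof}
Choose a thin ellipsoid in $W$ through $x_1$ and a point of $W'$. Let
$d$ be the signed distance to it. For small $\varrho$, the
hypersurfaces $\{d=s\}$ with $|s|\le2\varrho$ are smooth and connected,
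lie in $W$ and meet $W'$. Set $V=\{|d|<\varrho\}$. If
$2n\tau<\varrho^2$, comparison with balls shows that
$F_\tau(\{|d|\ge2\varrho\})$ misses $V$.

By Lemma~\ref{extinct lem}, $F_\tau(\{d=s\}\setminus W')=\emptyset$ for
each such $s$. By (L2) and compactness, the same holds for
$\{|d-s|\le\eta\}\setminus W'$ with some $\eta=\eta(s)>0$. Hence there
is a partition $-2\varrho=s_0<\dots<s_k=2\varrho$ with
\[F_\tau\big(\{s_{i-1}\le d\le s_i\}\setminus W'\big)=\emptyset
 \quad\text{for all }i.\]
Set $\Sigma_i=\{d=s_i\}$. The complement of $N\cup W'$ misses every
$\Sigma_i$. So it splits into closed pieces at positive distance from
each other: one in $\{|d|\ge2\varrho\}$ and one in each set
$\{s_{i-1}\le d\le s_i\}\setminus W'$. By (L3), its flow at time $\tau$
misses $V$.
\end{proof}

We now fix $A$, $f$ and $E$ as in Theorem~\ref{domain thm}. Choose
non-empty open convex sets $W_1\supset W_2\supset\dots$ in
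$A\setminus E$ such that each compact subset of $A$ meets only finitely
many of the $\overline{W_k}$. If $A=\R^{n+1}$, take half-spaces.
Otherwise take a ball in $A$ that touches $\partial A$, and intersect
it with small balls about a point of contact.

Pick $x_0\in W_1$ and $t_0>0$ with $x_0\in I_{t_0}(W_1)$. By
Theorem~\ref{weak thm}, the largest solution starting from $f$ is
finite at $(x_0,t_0)$. Let $z_0$ exceed its value there, and set
$X^-=(x_0,z_0)$ and $X^+=(x_0,z_0+1)$. For a smooth maximal function
$g$ on $A$ and an open set $U\subset\R^{n+1}$, we call $(g,U)$ a
\emph{switch} if
\[X^-\notin F_{t_0}(\{z\le g\})\quad\text{and}\quad
 X^+\in I_{t_0}\big(\{z<g\}\cup(U\times\R)\big).\]
By Proposition~\ref{ext prop}, $(f,W_1)$ is a switch.

\begin{proposition}\label{switch prop}
If $(g,W_k)$ is a switch, there is a non-negative
$h\in C^\infty_c(W_k)$ such that $(g+h,W_{k+1})$ is a switch.
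\end{proposition}
\begin{proof}
Apply Lemma~\ref{fill lem} with $W=W_k$ and $W'=W_{k+1}$. By (L2),
finitely many of the resulting neighbourhoods suffice to make
$(g,V_1\cup\dots\cup V_j\cup W')$ a switch. We remove them one at a
time. Suppose, then, that $(g,V\cup U)$ is a switch, where $V$ is one
of these neighbourhoods and $U\supset W'$. We must find a non-negative
$h\in C_c^\infty(W)$ such that $(g+h,U)$ is a switch.

Set $G=\{z<g\}\cup(U\times\R)$. By (L2), there is an open set
$G'\Subset G$ with $X^+\in I_{t_0}(G'\cup(V\times\R))$. Flows of open
sets are open in space-time. So for small $\tau>0$,
\begin{equation}\label{delay}
 X^+\in I_{t_0-\tau}\big(G'\cup(V\times\R)\big)\quad\text{and}\quad
 G'\subset I_\tau(G).
\end{equation}
Take $\Sigma_i$ and $\Gamma$ from Lemma~\ref{fill lem} for this $\tau$.
Apply Lemma~\ref{extinct lem} with $O=\{z>g\}$ and
$\Sigma=O\cap\bigcup_i(\Sigma_i\times\R)$. The components of $\Sigma$
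are the sets $O\cap(\Sigma_i\times\R)$, and none of them lies in
$\Gamma\times\R$. Hence
\[F_{t_0}\big(\{z\le g\}\cup(\Gamma\times\R)\big)=F_{t_0}(\{z\le g\})\not\ni X^-.\]
By (L2), there is an open set $N$ with $\Gamma\subset N\Subset W$ and
\begin{equation}\label{off}
 X^-\notin F_{t_0}\big(\{z\le g\}\cup(\overline N\times\R)\big).
\end{equation}
On the other hand, Lemma~\ref{fill lem} and \eqref{delay} give
$I_\tau(G\cup(N\times\R))\supset G'\cup(V\times\R)$. By \eqref{delay}
and the semigroup property,
\[X^+\in I_{t_0}\big(G\cup(N\times\R)\big).\]

Let $h_0$ be smooth, positive on $N$ and zero elsewhere. As
$\lambda\to\infty$, the sets $\{z<g+\lambda h_0\}$ increase to
$\{z<g\}\cup(N\times\R)$. By (L2), the pair $(g+\lambda h_0,U)$
satisfies the second condition for a switch if $\lambda$ is large. By
\eqref{off}, it satisfies the first for every $\lambda\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{domain thm}]
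Proposition~\ref{switch prop} yields switches $(g_k,W_k)$ with $g_1=f$
and $0\le g_{k+1}-g_k\in C^\infty_c(W_k)$. On each compact subset of
$A$ the sequence is eventually constant. So $u_0=\lim g_k$ is smooth
and maximal, and it equals $f$ on $E$.

For every $k$ we have
\[X^-\in I_{t_0}(\{z>g_k\})\subset F_{t_0}(\{z\ge g_k\}),\qquad
 X^+\in F_{t_0}\big(\{z\le u_0\}\cup(\overline{W_k}\times\R)\big).\]
The sets $\{z\ge g_k\}$ decrease to $\{z\ge u_0\}$. The sets
$\{z\le u_0\}\cup(\overline{W_k}\times\R)$ decrease to $\{z\le u_0\}$,
because $u_0=\infty$ outside $A$. By (L2) and
Proposition~\ref{ext prop},
\[\umin(x_0,t_0)\le z_0<z_0+1\le\umax(x_0,t_0).\]
Theorem~\ref{weak thm}\,(i) gives uncountably many solutions. If $A$ is
a ball, part (ii) of that theorem places the open set $\Omega_t$
between the open and the closed shrinking ball. So it equals the open
one.
\end{proof}

\appendix
\section{Known results for level set flow}\label{app}

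For every bounded uniformly continuous $w_0\colon\R^m\to\R$, the
equation
\begin{equation}\label{weq}
 \dot w=\left(\delta^{ij}-\frac{w^iw^j}{|Dw|^2}\right)w_{ij},\qquad w(\cdot,0)=w_0,
\end{equation}
has a unique bounded uniformly continuous viscosity solution. The sets
$\{w\ge0\}$, $\{w>0\}$ and $\{w=0\}$ depend only on the corresponding
sets for $w_0$. For closed $K=\{w_0\ge0\}$ and open $G$ we set
\[F_t(K)=\{w(\cdot,t)\ge0\},\qquad
 I_t(G)=\R^m\setminus F_t(\R^m\setminus G).\]
The space-time tracks $F(K)$ and $I(G)$ are closed and relatively open,
respectively. The set $I_t(A)$ is the one denoted by $\mathcal D_t$ in
\cite{SS}.

A closed set $Z\subset\R^m\times[0,\infty)$ is a \emph{weak set flow}
if every smooth compact embedded mean curvature flow that is disjoint
from $Z$ at its initial time remains disjoint from $Z$.

The following facts are standard. See \cite{ES} and
\cite[Chapters 3 and 4]{Giga} for \eqref{weq}, and
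\cite[Section 10]{Ilm2} and \cite{HW} for weak set flows.
\begin{enumerate}
\item[(L1)] $F(K)$ is a weak set flow, and it contains every weak set
flow that starts in $K$. Both $F_t$ and $I_t$ are monotone semigroups.
They commute with translations and with taking products with $\R$, and
they move balls classically. Moreover,
$I_t(G)\subset F_t(\overline G)$.
\item[(L2)] If closed sets $K_j$ decrease to $K$, then $F(K_j)$
decreases to $F(K)$. Equivalently, if open sets $G_j$ increase to $G$,
then $I(G_j)$ increases to $I(G)$. In particular, each compact subset
of $I(G)$ lies in $F(K')$ for some compact $K'\subset G$.
\item[(L3)] If $K_1$ and $K_2$ have positive distance, then
$F(K_1\cup K_2)$ is the disjoint union of $F(K_1)$ and $F(K_2)$.
\item[(L4)] If uniformly bounded and uniformly Lipschitz initial values
converge locally uniformly, then the corresponding solutions of
\eqref{weq} converge locally uniformly to the solution starting from
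the limit.
\end{enumerate}

\end{document}
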